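\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sky}{Sky}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{Im}
\newcommand{\tSky}{\widetilde{\Sky}}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
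\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\title[Passive inverse problem for Einstein's equations]{Passive inverse problem for Einstein's equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an observer who emits nothing can determine the geometry of its past from the statistics of a weak random background of gravitational waves. The spacetime solves the Einstein-scalar field equations with an unknown number of unobserved fields and an unknown potential. The spectrum of the waves is unknown, and the metric is recorded in arbitrary coordinates near an arbitrarily short piece of a world line. Unless light cones refocus perfectly, the second and fourth order correlations of the recorded metric determine the spacetime up to isometry in the whole region swept out by the past light cones of the observer, back to the initial time. In vacuum, and for one scalar field with non-vanishing gradient and analytic potential, they determine the entire observable universe, including its topology. The method uses the correlations that the non-linearity creates between waves which have crossed on their way to the observer.
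\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper gives a method for solving inverse problems for Einstein's equations when the observer has no source at its disposal. Kurylev, Lassas, Oksanen and Uhlmann \cite{KLOU} proved that the non-linear response to sources placed near a world line determines the conformal structure of spacetime in the chronological diamond spanned by that world line. In their experiment the observer must generate gravitational waves, which is beyond present technology. It must also wait for them to return, so the recovered region shrinks to a point with the duration of the experiment. The large scale structure of the Universe, one of the motivations in \cite{KLOU}, is out of reach of any such experiment.

The physical question addressed here is whether an observer who only listens, for an arbitrarily short time, can determine the geometry of its past. We suppose that spacetime is filled with a weak random background of gravitational waves. High frequency waves arriving along different light rays are essentially independent, unless they have met on the way and scattered off each other. We show that the correlations created by this scattering locate the points where it took place and determine the metric there.

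We turn to the precise setting. Let $M$ be a connected $1+3$-dimensional manifold. For a Lorentzian metric $g$ and scalar fields $\phi:M\to\R^L$, $L\ge0$, consider the equations
\begin{equation}\label{ein}
\Ein(g)=d\phi\otimes d\phi-\Big(\tfrac12\pair{d\phi,d\phi}_g+\cV(\phi)\Big)g,
\qquad \Box_g\phi=\cV'(\phi),
\end{equation}
where $\cV$ is smooth and the components of $\phi$ are summed over. For $L=0$ these are the vacuum equations with cosmological constant $\cV$. A \emph{background} is a smooth solution $\hat u=(\hat g,\hat\phi)$ for which $(M,\hat g)$ is globally hyperbolic. We fix a smooth Cauchy temporal function $t$, see \cite{BS}, and write $\Sigma=\{t=0\}$ and $M_+=\{t\ge0\}$. The surface $\Sigma$ is the time at which the random waves are released.

Let $V\subset\R^4$ be a bounded connected open set, let $\hat\Phi:\overline V\to\{t>0\}$ be a smooth embedding, and let $\mu:[0,1]\to V$ be a curve whose image under $\hat\Phi$ is timelike and future pointing. The observer makes its measurements in $U=\hat\Phi(V)$, and $p^-=\hat\Phi(\mu(0))$, $p^+=\hat\Phi(\mu(1))$ are the end points of its world line. Perturbations of $\hat u$ are needed only in the relatively compact set $\cO=I^-(U')\cap M_+$, where $U'$ is some relatively compact open neighbourhood of $\overline U$. We write them in the wave gauge
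\begin{equation}\label{gauge}
Z(u)_a:=g_{ab}g^{cd}(\Gamma^b_{cd}-\hat\Gamma^b_{cd})-2(\phi-\hat\phi)\cdot\partial_a\hat\phi=0,\qquad u=(g,\phi).
\end{equation}
The linearization of \eqref{ein}--\eqref{gauge} at $\hat u$ has the form $Pv=0$, $Gv=0$, where $P$ is a wave operator and $G=DZ(\hat u)$, see Section \ref{sec_wave}. Let $E=P^{-1}_{\rm ret}-P^{-1}_{\rm adv}$. The pairing $(\cdot,\cdot)$, the spaces $\cP_\xi$ of polarizations, and pseudodifferential polynomials are defined in Section \ref{sec_not}.

\begin{definition}\label{def_noise}
A \emph{stochastic background} on $\hat u$ is a triple $(W,u,\Phi)$ with the following properties.
\begin{itemize}
\item[(B1)] $W$ is a centred Gaussian random element of a Hilbert space $\cX$ of solutions to $Pv=0$ on $M$ that satisfy $Gv=0$ in $\cO$. Their Cauchy data on $\Sigma$ are supported in a fixed compact set, and $\cX$ carries the $H^{m_0}\times H^{m_0-1}$ norm of the data, $m_0\ge12$. The covariance operator $\cC f=\EE[(f,W)W]$ equals $EQE^t$ modulo an operator with smooth kernel. Here $Q$ is a real classical pseudodifferential operator of order $1-s<0$ with compactly supported kernel.
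\item[(B2)] There is a real function $q$ on the null covectors such that, for $e\in\cP_\xi$, the principal symbol of $Q$ at $(x,\xi)$ maps $(e,0)$ to $(q(x,\xi)e+\xi\odot X,0)$ for some $X$. For every null covector $\xi$ over $U$,
\begin{equation}\label{def_n}
n(\xi):=\frac12\int q(\gamma(\tau),\dot\gamma(\tau)^\flat)\,d\tau>0,
\end{equation}
where $\gamma$ is the inextendible geodesic with initial velocity $\xi^\sharp$.
\item[(B3)] $u=(g,\phi)$ is a $C^4$ map from a ball $\{\|v\|<r_0\}$ in $\cX$ to $C^{10}(\overline\cO)$, with $u(0)=\hat u$ and $Du(0)v=v$. Its values solve \eqref{ein}--\eqref{gauge} in $\cO$. The Cauchy data of $D^2u(0)$ and $D^3u(0)$ on $\Sigma\cap\cO$ are pseudodifferential polynomials in the Cauchy data of their arguments.
\item[(B4)] $\Phi$ is a $C^4$ map from the same ball to the $C^{10}$ embeddings $\overline V\to\cO$, with $\Phi(0)=\hat\Phi$.
\end{itemize}
\end{definition}

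The random spacetime of amplitude $\epsilon$ is $u(\epsilon W)$. By (B1), its linear part has the statistics of waves radiated by a random source whose covariance is singular only on the diagonal. By (B2), gravitational waves arrive from all directions, and at top order they are unpolarized and uncorrelated with the scalar fields. Their spectrum $n$ is homogeneous of degree $-s$ and may depend on the direction.

The constraint equations force the initial data to be non-Gaussian, and (B3) allows any such non-Gaussianity that is of short range. Some condition of this type is needed, or the correlations that we look for could be planted in the initial data. Finally, (B4) lets the position and the coordinates of the observer depend on the noise in an arbitrary, possibly non-local, way. Stochastic backgrounds exist whenever the observer does not see all of $\Sigma$, and otherwise whenever the linearized constraint operator is surjective. This is shown in Appendix A.

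The observer records only the metric, and the data are the probability laws
\begin{equation}\label{data}
\mathcal D_\epsilon=\text{the law of }\ \Phi(\epsilon W)^*g(\epsilon W)\ \text{ in }C^9(\overline V).
\end{equation}
On the event $\|\epsilon W\|\ge r_0$, whose probability is $O(\epsilon^\infty)$, the recorded metric is defined to be $\hat\Phi^*\hat g$. Conjugate points and caustics are allowed. We exclude only the perfect refocusing of light:
\begin{itemize}
\item[(NR)] If $z\ne z'$ are points of $J^-(U)\cap M_+$, the set of null directions at $z$ whose geodesics pass through $z'$ has empty interior.
\end{itemize}
The region swept out by the past light cones of the observer is
\[
\cS=\{t>0\}\cap I^-(p^+)\setminus J^-(p^-).
\]

\begin{theorem}\label{th_main}
Consider two backgrounds $(M,\hat g,\hat\phi)$ and $(\tilde M,\tilde g,\tilde\phi)$, each with a stochastic background, and with the same $V$ and $\mu$. The numbers of scalar fields, the potentials and the triples $(W,u,\Phi)$ may differ. Suppose that the first background satisfies (NR). If $\mathcal D_\epsilon=\tilde{\mathcal D}_\epsilon$ for a sequence of amplitudes $\epsilon\to0$, then there is an isometry
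\[
F:(\cS,\hat g)\to(\tilde\cS,\tilde g)
\]
which is the identity near $\mu((0,1))$ in the coordinates $V$.
\end{theorem}

In particular, the stress-energy tensor of the unobserved matter is determined in $\cS$. In two basic cases we obtain the whole observable universe
\[
D=\{t>0\}\cap I^-(p^+).
\]

\begin{corollary}\label{cor_main}
In the situation of Theorem \ref{th_main}, assume that either
\begin{itemize}
\item[(a)] both backgrounds are vacuum, $L=\tilde L=0$; or
\item[(b)] $L=\tilde L=1$, both potentials are real-analytic, and $d\hat\phi$ has no zeros in $\cS$.
\end{itemize}
Then the potentials coincide, in case (b) after a substitution $\tilde\phi\mapsto\pm\tilde\phi+c$, and $D$ and $\tilde D$ are globally hyperbolic developments of the same initial data. In particular, $D$ and $\tilde D$ are diffeomorphic, and they embed isometrically into one maximal development by maps that agree on $\cS$ via $F$.
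\end{corollary}

\begin{remark}
The set $\cS$ contains the diamond $I^+(p^-)\cap I^-(p^+)$, and it reaches back to $\Sigma$ however short $\mu$ is. In Corollary \ref{cor_main}, the only feature of $D$ left undetermined is where $\Sigma$ cuts off the past of $p^-$.
\end{remark}

\begin{remark}
Condition (NR) holds if there are no null conjugate points. It also holds if $\hat g$ is conformal to a real-analytic metric and $\Sigma$ is not compact. Indeed, if an open set of future null directions at $z$ leads to $z'$, then all of them do, by analytic continuation over the sphere of directions. Then $\partial J^+(z)$ is compact, which is impossible by the argument in Penrose's singularity theorem. The condition fails in the Einstein static universe once the past is long enough to contain antipodal points.
\end{remark}

\begin{remark}
The proof uses only the leading terms, of orders $\epsilon^2$ and $\epsilon^6$, of second and fourth cumulants of the recorded metric. It is therefore enough that $\mathcal D_\epsilon$ and $\tilde{\mathcal D}_\epsilon$ agree up to $O(\epsilon^7)$ in total variation. These are ensemble statistics in the weak field limit. We make no claim about a single realization or about stability.
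\end{remark}

\subsection{Notations and definitions}\label{sec_not}

The signature is $(-,+,+,+)$. Causal relations, covariant derivatives, traces and the contraction $\pair{\cdot,\cdot}$ refer to $\hat g$ unless another metric is indicated. A covector $\xi$ is future pointing if $\xi^\sharp$ is. We write $\odot$ for the symmetrized product, $\iota_\xi h=h(\xi^\sharp,\cdot)$, and $Ih=h-\frac12(\tr h)\hat g$. Perturbations $v=(h,\psi)$ are sections of $\Sym^2\oplus\R^L$, and $h$ is identified with $(h,0)$. They are paired by the bilinear form
\begin{equation}\label{pairing}
(v,v')=\int\Big(\tfrac14\pair{Ih,h'}+\psi\cdot\psi'\Big)dV_{\hat g},
\end{equation}
and transposes are taken with respect to this form. For a null covector $\xi\neq0$ we set
\[
\cP_\xi=\{e\in\Sym^2;\ \tr e=0,\ \iota_\xi e=0\}.
\]
Tensors $\xi\odot X$ are called \emph{pure gauge}. Modulo these, $\cP_\xi$ is the two-dimensional space of trace-free symmetric tensors on $\xi^\perp/\R\xi$, on which $\pair{\cdot,\cdot}$ is positive definite.

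A \emph{pseudodifferential polynomial} is a multilinear map on sections over $\Sigma$ that is built, by finitely many sums and compositions, from properly supported classical pseudodifferential operators and smooth pointwise multilinear maps. All multilinear maps are extended to complex arguments multilinearly.

\subsection{Earlier results}

The use of non-linear wave interaction in inverse problems goes back to Kurylev, Lassas and Uhlmann \cite{KLU} for semilinear equations and to \cite{KLOU} for Einstein's equations. The result of \cite{KLOU} needs at least four scalar fields with linearly independent differentials near the observer. Uhlmann and Wang \cite{UW} recovered the isometry class in the diamond under a microlocal linearization stability condition. See also \cite{FLO} for disjoint sources and receivers, and \cite{HSUZ} for scattering data. In all these works the incoming waves are chosen by the experimenter. We borrow three ideas from this literature: detection in normal coordinates \cite{KLOU}, interaction of Gaussian beams \cite{FO}, and recovery of the conformal factor from the strength of the interaction \cite{LUW,UW}.

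The passive Lorentzian results known to us start from geometric data. In \cite[Th.~1.2]{KLU} and \cite{HU} one is given the light observation sets of individual points. In \cite{BIL,La} one is given the skies of points, a notion from the work of Low, or their shadows. These data determine the conformal class. In our problem no point sources are present, and the skies have to be extracted from the noise. Our last step, from a neighbourhood of the past light cone to its interior, follows the programme of observational cosmology \cite{ENMSW}.

Imaging by two-point correlations of ambient noise is a well developed subject for linear waves \cite{GP}. Helin, Lassas, Oksanen and Saksala \cite{HLOS} determined a Riemannian metric in this way, even from one realization. They use infinite time averages and the Boundary Control method, and both require time-independent coefficients. Random fields with pseudodifferential covariance were used in inverse scattering in \cite{LPS}.

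The mechanism that we exploit has well known physical counterparts. The factor $\Delta$ in \eqref{def_Delta} is the collision factor of Hasselmann's kinetic equation \cite{Ha}; see \cite{GN} for gravitational waves. Green and Porto \cite{GrP} explain how real interactions of classical fluctuations produce singular cosmological correlators. In holography, singularities of correlators due to scattering at a bulk point have been proposed as a way to recover the conformal metric \cite{MSZ,EH}. Four-point correlators of gravitational wave backgrounds are studied with other aims in \cite{CMT,KSV}. We know of no earlier uniqueness theorem for a time-dependent spacetime from such data.

\section{Outline of the proof}

Consider first the model equation $\Box u=u^3$, with a random solution
\[
u=\epsilon W+\epsilon^3\,\Box_{\rm ret}^{-1}(W^3)+\cdots .
\]
Let $f_1,\dots,f_4$ be test functions in $U$ and set $w_j=\Box^{-1}_{\rm adv}f_j$. By Wick's formula, the fourth cumulant of the variables $(f_j,u)$ is, to leading order,
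\[
6\epsilon^6\sum_{j=1}^4\int w_j\prod_{k\ne j}\cC f_k .
\]
We choose $f_j$ so that $w_j$ is a Gaussian beam along a light ray $\gamma_j$ that ends in $U$. Then $\cC f_j\approx\beta_jw_j$, where $\beta_j$ is $\mp i$ times the spectrum on $\gamma_j$. The covariance thus singles out from the noise a wave that travels along a ray of our choice, and this replaces the active source. The cumulant becomes
\[
6\epsilon^6\,\beta_1\beta_2\beta_3\beta_4\Big(\sum_{j}\beta_j^{-1}\Big)\int w_1w_2w_3w_4 .
\]
At high frequency the integral is negligible unless the four rays meet at a point where their covectors sum to zero. This can happen for rays that all run from that point to $U$, since real noise contains both signs of the frequency. The sum $\sum\beta_j^{-1}$ vanishes for a thermal spectrum, which has $s=1$. We show that it is generically non-zero when $s>1$.

For Einstein's equations, the initial data are not Gaussian, the coordinates of the observer are random, and the quadratic terms give further Wick contractions. In Section \ref{sec_obs} we construct observables that are insensitive to the choice of coordinates. In Section \ref{sec_int} we show that the above formula survives, with the scattering amplitude of four gravitational waves as an additional factor. This amplitude has a pole of definite sign in the forward direction. Hence it does not vanish, and different intersection points cannot cancel each other.

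In Section \ref{sec_geo} we recover, for each point, the set of rays that join it to the observer. This gives the conformal class. The size of the cumulant then gives the conformal factor.

\section{Construction of high frequency observables}\label{sec_obs}

In this section and the next we work with one background and identify $V$ with $U$.

\subsection{Einstein's equations as a system of wave equations}\label{sec_wave}

Equations \eqref{ein} are the Euler--Lagrange equations of the action
\[
\cA(u)=\int\big(\tfrac12R(g)-\tfrac12\pair{d\phi,d\phi}_g-\cV(\phi)\big)dV_g .
\]
Define $\cE(u)$ by $D\cA(u)v=(\cE(u),v)$ for compactly supported $v$, and put $\cE_m=D^m\cE(\hat u)$. Then $\cE_m$ is an $m$-linear differential operator of total order at most two, and $\cE_1$ is symmetric. Let
\[
\cK X=(\cL_X\hat g,X\hat\phi),\qquad G(h,\psi)=\dv Ih-2\psi\cdot d\hat\phi .
\]
Then $G=DZ(\hat u)$, and integration by parts gives
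\begin{equation}\label{KG}
(\cK X,v)=-\tfrac12\int\pair{X,Gv}\,dV_{\hat g}.
\end{equation}
Diffeomorphism invariance gives $\cE_1\cK=0$, and hence $G\cE_1=0$. By the formula for the linearized Ricci tensor, modulo terms of order zero,
\[
\cE_1(h,\psi)\equiv\Big(\Box h-2\nabla_{(a}(\dv Ih)_{b)}+4\nabla_{(a}\hat\phi\cdot\nabla_{b)}\psi,\ \ \Box\psi-\pair{\dv Ih,d\hat\phi}\Big),
\]
where $\Box=\nabla^a\nabla_a$. Therefore
\begin{equation}\label{def_P}
P:=\cE_1+\cK G=\Box+\text{terms of order zero}.
\end{equation}
This is the reason for the last term in \eqref{gauge}; compare \cite{Hack}. The operator $P$ is symmetric by \eqref{KG}, so $E^t=-E$. Moreover $GP=(G\cK)G$, and $G\cK$ is also of the form $\Box$ plus terms of order zero.

For $v_j,v_k,v_l\in\cX$ write $v_{jk}=D^2u(0)(v_j,v_k)$ and $v_{jkl}=D^3u(0)(v_j,v_k,v_l)$. Differentiating $\cE(u)=0$ we obtain, in $\cO$,
\begin{align}
\cE_1v_{jk}&=-\cE_2(v_j,v_k),\label{eq2}\\
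\cE_1v_{jkl}&=-\cE_3(v_j,v_k,v_l)-\cE_2(v_{jk},v_l)-\cE_2(v_{kl},v_j)-\cE_2(v_{jl},v_k).\label{eq3}
\end{align}
Also $Gv_{jk}=-D^2Z(\hat u)(v_j,v_k)$. Thus $Pv_{jk}$ is a bilinear differential expression in $v_j$ and $v_k$ of total order at most two.

\subsection{Gaussian beams}

A family of smooth sections depending on $\lambda\ge1$ is \emph{negligible} if all its derivatives are locally $O(\lambda^{-\infty})$. Let $c$ be a finite set or an inextendible null geodesic. Let $\theta$ be a smooth complex function near $c$ such that $\theta=0$ and $d\theta$ is real on $c$, and $\im\theta$ is locally bounded below by a positive multiple of $\operatorname{dist}(\cdot,c)^2$. A family is \emph{Gaussian of order $m$}, with core $c$ and phase $\theta$, if up to a negligible family it equals $e^{i\lambda\theta}a$, where $a\sim\sum_{j\ge0}\lambda^{m-j}a_j$ is supported near $c$. We call $a_0|_c$ its \emph{symbol}. Such a family is negligible away from $c$. We use the following standard facts, see \cite{MS,Ra}.
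\begin{itemize}
\item[(G1)] Suppose that $d\theta\ne0$ on $c$. A properly supported classical pseudodifferential operator of order $m'$ maps a Gaussian family of order $m$ to one of order $m+m'$ with the same phase, and multiplies the symbol by its principal symbol at $d\theta$. The integral of a compactly supported Gaussian family against a smooth function is $O(\lambda^{-N})$ for every $N$, with a constant controlled by finitely many derivatives of that function.
\item[(G2)] If $c$ is finite and $\pair{d\theta,d\theta}\ne0$ on $c$, then a Gaussian family of order $m$ equals, up to a negligible family, $P$ applied to a Gaussian family of order $m-2$ supported near $c$. The amplitudes are found by successive division by $\pair{d\theta,d\theta}$.
\item[(G3)] If $c=\{z\}$ and $d\theta(z)=0$, the integral of a density valued Gaussian family of order $m$ is
\[
\lambda^{m-2}\Big(\int_{T_zM}e^{\frac i2\nabla^2\theta(x,x)}a_0(z)+o(1)\Big).
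\]
\end{itemize}

Let $\xi$ be a null covector at $y\in V$, and let $\gamma$ be the geodesic with $\dot\gamma(0)=\xi^\sharp$. We extend $\xi$ along $\gamma$ by parallel transport. Set $\varsigma=1$ if $\xi$ is future pointing and $\varsigma=-1$ otherwise. There is a phase $\theta$ with core $\gamma$ such that $d\theta=\xi$ on $\gamma$ and $\pair{d\theta,d\theta}$ vanishes to infinite order on $\gamma$, regardless of conjugate points \cite{Ra}. Its Taylor series along $\gamma$ is determined by its restriction to a spacelike hypersurface through $y$. This restriction can be chosen freely, subject to the above conditions at $y$. Define the non-vanishing function $\rho$ on $\gamma$ by
\begin{equation}\label{rho}
\dot\rho+\tfrac12(\Box\theta)\rho=0,\qquad\rho(0)=1.
\end{equation}

\begin{lemma}\label{lem_transport}
Let $H$ be a compactly supported Gaussian family of order $m$ with phase $\theta$ and symbol $\rho H_0$. Then $P^{-1}_{\rm ret}H$ and $P^{-1}_{\rm adv}H$ are Gaussian of order $m-1$ with phase $\theta$. The symbol of $EH$ is
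\[
\frac{\varsigma}{2i}\,\rho\int H_0(\tau)\,d\tau,
\]
where the fibres along $\gamma$ are identified by parallel transport.
\end{lemma}

\begin{proof}
By \eqref{def_P},
\[
P(e^{i\lambda\theta}a)=e^{i\lambda\theta}\big(-\lambda^2\pair{d\theta,d\theta}a+2i\lambda(\nabla_{\nabla\theta}+\tfrac12\Box\theta)a+Pa\big),
\]
and the first term is negligible. The Taylor coefficients of the amplitudes along $\gamma$ are therefore found successively from linear ordinary differential equations. The first of these is $2i\nabla_{\dot\gamma}(a_0/\rho)=H_0$. Take the solutions that vanish before the support of $H$, and apply Borel's lemma. The resulting family solves $Pv=H$ up to a negligible error, and it is negligible near a Cauchy surface in the past of $\operatorname{supp}H$. By energy estimates it differs negligibly from $P_{\rm ret}^{-1}H$. The advanced case is the same, and subtracting the two symbols gives the formula.
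\end{proof}

\begin{lemma}\label{lem_test}
Let $e\in\cP_\xi$ be real, and extend it along $\gamma$ by parallel transport. In any small ball $B$ about $y$ there is a compactly supported Gaussian family $f$ of symmetric tensors, with phase $\theta$ and depending only on $\hat g|_V$ and the choices made, such that:
\begin{itemize}
\item[(i)] $Gf$ is negligible.
\item[(ii)] $w=P^{-1}_{\rm adv}f$ is Gaussian of order $0$, with symbol $\rho e$ on the part of $\gamma$ that precedes $B$. The difference $\cE_1w-f$ is negligible.
\item[(iii)] $\cC f$ is Gaussian of order $-s$, with symbol $\rho(\beta e+\xi\odot X)$ for some $X$, where
\[
\beta=-i\varsigma\,n(\xi).
\]
\item[(iv)] $(\overline f,\cC f)=\lambda^{-s-1/2}(c\,n(\xi)+o(1))$, where $c$ depends only on $f$ and $\hat g|_V$, and $c>0$ if $\pair{e,e}>0$.
\end{itemize}
We call $f$ a \emph{test section} for $(y,\xi,\theta,e)$.
\end{lemma}

\begin{proof}
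Let $\chi(\tau)\ge0$ be smooth, supported near $0$, with integral one. We look for $f\sim e^{i\lambda\theta}\sum_j\lambda^{1-j}f_j$ with $f_0=-2i\varsigma\chi\rho e$ on $\gamma$. The bundle map $a\mapsto\iota_{d\theta}Ia$ is surjective near $y$, because $d\theta\ne0$, and $e$ lies in its kernel on $\gamma$. Take $f_0$ in this kernel, with support in $B$, and solve $\iota_{d\theta}If_{j+1}=i\dv If_j$ with a smooth right inverse. Borel summation gives (i).

By Lemma \ref{lem_transport}, the family $-Ef$ has order $0$ and symbol $\rho e$, and before $B$ this is also the symbol of $w$. Since $(G\cK)Gw=Gf$ and $Gw$ vanishes in the far future, $Gw$ is negligible. Now (ii) follows from \eqref{def_P}.

By (B1) and (G1), $\cC f=EQ(-Ef)$ up to a negligible family. By (B2), $Q(-Ef)$ has order $1-s$ and symbol $\rho qe$ modulo pure gauge. Pure gauge tensors are preserved by parallel transport along $\gamma$, so Lemma \ref{lem_transport} gives (iii).

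Finally, the pointwise pairing of the symbols of $\overline f$ and $\cC f$ is $\frac12n(\xi)\chi|\rho|^2\pair{e,e}$. Integration of $e^{-2\lambda\im\theta}$ in the three directions transversal to $\gamma$ gives (iv).
\end{proof}

The spectrum $n$ is smooth and constant along bicharacteristics. It is even in $\xi$, since $Q$ and $q$ are real, and it is homogeneous of degree $-s$.

\subsection{Receiving in arbitrary coordinates}

Let $f$ be a test section supported in a small normal ball $B$ about $y$, and let $B'\subset V$ be a slightly larger ball. For a metric $g'$ on $V$ in a small $C^9$ neighbourhood of $\hat g$, define
\[
O_f(g')=(f,\ \Xi^*g'-\hat g),\qquad\Xi=\exp_y^{g'}\circ(\exp_y^{\hat g})^{-1}.
\]
Outside this neighbourhood put $O_f=0$. For each $\lambda$, this is a bounded Borel function of the recorded metric. We write
\[
O(v)=O_f(\Phi(v)^*g(v)),\qquad O^{(m)}=D^mO(0).
\]
A family in $\cX$ is \emph{tame} if its norm is polynomially bounded in $\lambda$.

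\begin{lemma}\label{lem_obs}
The function $O$ is $C^4$ near $0\in\cX$, and the norms of $O^{(1)}$, $O^{(2)}$, $O^{(3)}$ are polynomially bounded in $\lambda$. Let $v_1,v_2,v_3$ be tame and let $v\in\cX$.
\begin{itemize}
\item[(i)] $O^{(1)}(v)=(f,v)+O(\lambda^{-\infty})\|v\|$.
\item[(ii)] If $v_1$ is negligible in $B'$, then
\[
O^{(2)}(v_1,v)=(f,D^2u(0)(v_1,v))+\ell(v)+O(\lambda^{-\infty})\|v\|.
\]
Here the functional $\ell$ is polynomially bounded on $C^{10}(B')$, and for each $N$ there are $m$ and $C$ such that $|\ell(v)|\le C\lambda^{-N}\|v\|_{C^m(B')}$ for smooth $v$.
\item[(iii)] If all $v_j$ and $v_{jk}$, $j\ne k$, are negligible in $B'$, then
\[
O^{(3)}(v_1,v_2,v_3)=(f,v_{123})+O(\lambda^{-\infty}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\alpha(v)$ be the $1$-jet of $\Phi(v)$ at $y$, regarded as a linear map from $T_yV$ to a tangent space of $M$. Such jets form a finite-dimensional manifold, on which we use local coordinates. Since isometries commute with exponential maps,
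\[
O(v)=(f,\Theta(g(v),\alpha(v))),\qquad
\Theta(g,\alpha)=\big(\exp^g\circ\,\alpha\circ(\exp_y^{\hat g})^{-1}\big)^*g-\hat g\quad\text{on }B.
\]
The map $\Theta$ depends only on $\alpha$ and $g|_{B'}$. By the smooth dependence of solutions to the geodesic equation on its coefficients and data, $\Theta$ is $C^4$ from $C^{m+10}(B')\times\{\text{jets}\}$ to $C^m(B)$ near $(\hat g,\alpha(0))$, for every $m\geq0$. This proves the first assertion.

Its derivatives at $(\hat g,\alpha(0))$, tested against $f$, have three properties. First, $D\Theta(h,a)=h+\cL_Y\hat g$, with $Y$ bounded in terms of $\|h\|_{C^{10}}+|a|$. The pairing $(f,\cL_Y\hat g)=(f,\cK Y)$ is $O(\lambda^{-\infty})$ times this quantity, by \eqref{KG} and Lemma \ref{lem_test}(i). Second, a derivative in which one metric argument is negligible in $B'$ is $O(\lambda^{-\infty})$ times the norms of the other arguments. Third, the derivatives in $\alpha$ alone are fixed smooth tensors, so their pairings with $f$ are $O(\lambda^{-\infty})$ by (G1).

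The chain rule now gives (i), (iii), and (ii) with
\[
\ell(v)=\big(f,\ D^2\Theta\big((0,D\alpha(0)v_1),(h,0)\big)\big),\qquad v=(h,\psi).
\]
The bounds for $\ell$ follow from (G1) and the mapping properties of $\Theta$.
\end{proof}

\section{Interaction of random waves}\label{sec_int}

\subsection{Expansion of the cumulants}

Let $f_1,\dots,f_4$ be test sections, and let $O_1,\dots,O_4$ be the corresponding functions on $\cX$. The joint law of the variables $O_j(\epsilon W)$ is determined by $\mathcal D_\epsilon$. Put $v_j=\EE[O_j^{(1)}(W)W]$.

\begin{lemma}\label{lem_cumulant}
For fixed $\lambda$, the covariance of $O_1(\epsilon W)$ and $O_2(\epsilon W)$ is $\epsilon^2O_1^{(1)}(v_2)+O(\epsilon^3)$. The joint cumulant of the four variables is $\epsilon^6c_4(\lambda)+O(\epsilon^7)$, where
\begin{equation}\label{c4}
c_4(\lambda)=\sum_{j}O_j^{(3)}(v_k,v_l,v_m)
+\sum_{j<k}\ \sum_{(l,m)}\EE\big[O_j^{(2)}(v_l,W)\,O_k^{(2)}(v_m,W)\big].
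\end{equation}
In each term $\{j,k,l,m\}=\{1,2,3,4\}$, and the inner sum is over the two orderings of $l,m$.
\end{lemma}

\begin{proof}
By Taylor's formula and Fernique's theorem, in every $L^p$ with $p<\infty$,
\[
O_j(\epsilon W)=\epsilon O_j^{(1)}(W)+\tfrac{\epsilon^2}2O_j^{(2)}(W,W)+\tfrac{\epsilon^3}6O_j^{(3)}(W,W,W)+O(\epsilon^4).
\]
Cumulants are multilinear, and a joint cumulant of multilinear forms in $W$ is the sum over connected Wick pairings. A connected graph on four vertices has at least three edges, so the fourth cumulant begins at order $\epsilon^6$. The graphs with three edges are the stars and the paths, and they give the two sums in \eqref{c4}.
\end{proof}

By Lemma \ref{lem_obs}(i), $v_j-\cC f_j=O(\lambda^{-\infty})$ in $\cX$. Replacing $v_j$ by $\cC f_j$ changes the expressions in Lemma \ref{lem_cumulant} only by $O(\lambda^{-\infty})$. From now on we set $v_j=\cC f_j$.

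\subsection{The amplitude of four gravitational waves}

In this section $\eta$ is a constant Lorentzian metric on $\R^4$, and all contractions refer to it. Let $\cE^0(g)=-\frac12\Ein(g)^{ab}\,dV_g$ be the Euler--Lagrange expression of the vacuum action. Consider plane waves $h_j=a_je^{i\xi_j\cdot x}$, $j=1,\dots,m$, whose covectors sum to zero. Let $\cA_m(h_1,\dots,h_m)$ be the contraction of $h_1$ with $D^{m-1}\cE^0(\eta)(h_2,\dots,h_m)$. It is a constant density and a polynomial in the $\xi_j$ and $a_j$. It is symmetric in its arguments because $\cE^0$ is variational. For covectors $\pm p$,
\begin{equation}\label{A2}
\cA_2(h,h')=\tfrac14\big(-\pair{p,p}\pair{Ia,a'}+2\pair{\iota_pIa,\iota_pIa'}\big)dV_\eta ,
\end{equation}
as follows from \eqref{KG} and \eqref{def_P}.

Now let $\xi_1,\dots,\xi_4$ be null, pairwise non-parallel, and of sum zero. Let each $a_j$ be the sum of an element of $\cP_{\xi_j}$ and a pure gauge tensor, so that $h_j$ solves the linearized vacuum equations. Define the symmetric tensor $J_{jk}$ by
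\[
\cA_3(ae^{-ip\cdot x},h_j,h_k)=\pair{a,J_{jk}}\,dV_\eta,\qquad p=\xi_j+\xi_k .
\]
The Bianchi identity at second order gives $\iota_pJ_{jk}=0$. As $\pair{p,p}\ne0$, it follows from \eqref{A2} that the plane wave solutions of
\begin{equation}\label{flat2}
D\cE^0(\eta)h_{jk}+D^2\cE^0(\eta)(h_j,h_k)=0
\end{equation}
with covector $p$ are exactly those with amplitude $4IJ_{jk}/\pair{p,p}+p\odot X$. We define
\begin{equation}\label{def_T}
T_\eta(\boldsymbol\xi,\boldsymbol a)=\cA_4(h_1,h_2,h_3,h_4)+\cA_3(h_1,h_2,h_{34})+\cA_3(h_1,h_3,h_{24})+\cA_3(h_1,h_4,h_{23}).
\end{equation}

\begin{lemma}\label{lem_T}
The density $T_\eta$ does not depend on the choice of the $h_{jk}$. It is multilinear in the $a_j$ and has the following properties.
\begin{itemize}
\item[(i)] It is invariant under permutations of the four waves, and it is unchanged when pure gauge tensors are added to the $a_j$.
\item[(ii)] $T_{\Omega^2\eta}(\boldsymbol\xi,\Omega^2\boldsymbol a)=\Omega^2T_\eta(\boldsymbol\xi,\boldsymbol a)$ for every constant $\Omega>0$.
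\item[(iii)] Fix $\xi_1,\xi_2$ and $a_1\in\cP_{\xi_1}$, $a_2\in\cP_{\xi_2}$. As $(\xi_3,\xi_4,a_3,a_4)\to(-\xi_1,-\xi_2,a_1,a_2)$,
\[
\pair{\xi_1,\xi_3}\,T_\eta(\boldsymbol\xi,\boldsymbol a)\to\tfrac18\pair{\xi_1,\xi_2}^2\pair{a_1,a_1}\pair{a_2,a_2}\,dV_\eta .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The term $p\odot X$ in $h_{34}$ does not contribute to $\cA_3(h_1,h_2,h_{34})$, since $\iota_pJ_{12}=0$, and likewise for the other terms. Hence
\begin{equation}\label{Tsym}
T_\eta=\cA_4(h_1,h_2,h_3,h_4)+\sum_{jk|lm}\frac{2\pair{J_{jk},IJ_{lm}}}{\pair{\xi_j,\xi_k}}\,dV_\eta ,
\end{equation}
where the sum is over the three partitions into pairs. As $\pair{\xi_j,\xi_k}=\pair{\xi_l,\xi_m}$, this expression is symmetric.

Consider $g=\eta+\sum\epsilon_jh_j+\sum_{j<k}\epsilon_j\epsilon_kh_{jk}$, with indices in $\{2,3,4\}$. The coefficients of $1$, $\epsilon_j$ and $\epsilon_j\epsilon_k$, $j\ne k$, in $\cE^0(g)$ vanish. By the Bianchi identity, the coefficient of $\epsilon_2\epsilon_3\epsilon_4$ is then divergence free with respect to $\eta$. Its contraction with $h_1$ is $T_\eta$, so $T_\eta=0$ if $a_1$ is pure gauge. Together with the symmetry this proves (i). Claim (ii) holds because the vacuum action is multiplied by $\Omega^2$ when $g$ is replaced by $\Omega^2g$.

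For (iii), observe that $J_{13}$ converges to the tensor $J$ defined by
\[
\pair{a,J}\,dV_\eta=\cA_3(a,\ a_1e^{i\xi_1\cdot x},\ a_1e^{-i\xi_1\cdot x}),\qquad a\text{ constant}.
\]
The right-hand side is the derivative of \eqref{A2} with respect to the constant metric $\eta$, in the direction $a$. The second term of \eqref{A2} is a product of two factors that vanish at $\eta$, so it does not contribute. In the first term, $\pair{\xi_1,\xi_1}$ vanishes at $\eta$ and has derivative $-a(\xi_1^\sharp,\xi_1^\sharp)$. Thus
\[
J_{13}\to\tfrac14\pair{a_1,a_1}\,\xi_1\otimes\xi_1,\qquad J_{24}\to\tfrac14\pair{a_2,a_2}\,\xi_2\otimes\xi_2 .
\]
These limits are trace free. The other two denominators in \eqref{Tsym} tend to $\pm\pair{\xi_1,\xi_2}\ne0$, and (iii) follows.
\end{proof}

The limit of $J_{13}$ is Isaacson's effective stress-energy tensor \cite{Is}, up to normalization, and (iii) is the familiar forward pole of graviton exchange.

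\subsection{Leading term of the fourth cumulant}

Let $y_1,\dots,y_4\in V$ be points no two of which are causally related. Let $f_j$ be a test section for $(y_j,\xi_j,\theta_j,e_j)$, and let $w_j$, $\rho_j$, $\beta_j$ be as in Lemma \ref{lem_test}. We take the balls $B_j'$ so small that their closures are causally unrelated. Let $\gamma_j$ be the past directed segment of the $j$th geodesic from $y_j$ to $\Sigma$.

A common point $z$ of the four segments is \emph{resonant} if $\sum_j\xi_j(z)=0$. For such a point we set
\begin{equation}\label{def_A}
A_z=\prod_{j=1}^4\rho_j(z)\int_{T_zM}\exp\Big(\frac i2\sum_{j=1}^4\nabla^2\theta_j(x,x)\Big)\,T_{\hat g(z)}\big(\boldsymbol\xi(z),\boldsymbol e(z)\big).
\end{equation}

\begin{proposition}\label{prop_main}
Suppose that the end points of $\gamma_1,\dots,\gamma_4$ on $\Sigma$ are distinct. Then
\begin{equation}\label{main_formula}
\lim_{\lambda\to\infty}\lambda^{3s}c_4(\lambda)=-\beta_1\beta_2\beta_3\beta_4\Big(\sum_{j=1}^4\beta_j^{-1}\Big)\sum_{z\ \mathrm{resonant}}A_z .
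\end{equation}
If the segments have no common point, then $c_4(\lambda)=O(\lambda^{-\infty})$.
\end{proposition}

\begin{proof}
We work in the compact set $J^-(\bigcup_j\overline{B_j'})\cap M_+\subset\cO$. Since the balls are causally unrelated, the $j$th geodesic misses $B_k'$ for $k\ne j$. For the same reason, two of the geodesics can meet in this set only at points of the segments $\gamma_j$. There are finitely many such points, none of them on $\Sigma$ or in the balls, and at each of them the two directions are different. In particular, $\xi_j+\xi_k$ is not null at any point of $\gamma_j\cap\gamma_k$. Below, $j,k,l,m$ are distinct.

\emph{Step 1. Cauchy data.} The Cauchy data of $v_j$ and $w_j$ are Gaussian families on $\Sigma$, whose core is the end point of $\gamma_j$. By (G1) this is preserved by pseudodifferential operators. Each term of a pseudodifferential polynomial in two or three of the $v_j$ contains an innermost product, whose factors have different cores. Such a product is negligible. Thus, by (B3), the Cauchy data of $v_{kl}$ and $v_{klm}$ are negligible.

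\emph{Step 2. Pairwise interactions.} The family $Pv_{kl}$ is Gaussian of order $2-2s$, with core $\gamma_k\cap\gamma_l$ and phase $\theta_k+\theta_l$. By (G2), Step 1 and energy estimates, $v_{kl}$ is Gaussian of order $-2s$ with the same core and phase. In particular, $v_k$ and $v_{kl}$ are negligible in $B_j'$.

\emph{Step 3. The second sum in \eqref{c4}.} Let $v\in\cX$ and $v'=D^2u(0)(v_l,v)$. By Lemma \ref{lem_test}(ii), integration by parts over $M_+$, and \eqref{eq2},
\[
(f_j,v')=-(w_j,\cE_2(v_l,v))+b+O(\lambda^{-\infty})\|v\|,
\]
where $b$ is an integral over $\Sigma$ that pairs the Cauchy data of $w_j$ with those of $v'$. The latter are a finite sum of terms $R_0(R_1d_l\cdot R_2d)$, where $d_l,d$ are the data of $v_l,v$ and the $R_i$ are pseudodifferential. After transposing $R_0$, the integrand of $b$ contains a product of two Gaussian families with different cores. Hence $b=O(\lambda^{-\infty})\|v\|$.

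In the interior term we move all derivatives off $v$. The boundary terms are negligible for the same reason. What remains is the pairing of $v$ with a Gaussian family with core in $\gamma_j\cap\gamma_l$ and phase $\theta_j+\theta_l$. By (G2), this family is $PH$ up to a negligible error, where $H$ is compactly supported in $\{t>0\}$. But $(PH,v)=(H,Pv)=0$. So Lemma \ref{lem_obs}(ii) gives
\[
O_j^{(2)}(v_l,v)=\ell_j(v)+O(\lambda^{-\infty})\|v\|,\qquad
O_k^{(2)}(v_m,v)=\ell_k(v)+O(\lambda^{-\infty})\|v\|.
\]
The expectation $\EE[\ell_j(W)\ell_k(W)]$ is $\ell_j\otimes\ell_k$ applied to the kernel of $\cC$. By (B1) and the propagation of singularities for $E$, this kernel is smooth at pairs of points that do not lie on a common null geodesic. It is therefore smooth near $\overline{B_j'}\times\overline{B_k'}$. The bounds for $\ell_j,\ell_k$ show that the second sum in \eqref{c4} is $O(\lambda^{-\infty})$.

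\emph{Step 4. The first sum in \eqref{c4}.} By Step 2 and Lemma \ref{lem_obs}(iii), and then by Lemma \ref{lem_test}(ii), integration by parts and Step 1,
\[
O_j^{(3)}(v_k,v_l,v_m)=(f_j,v_{klm})+O(\lambda^{-\infty})=(w_j,\cE_1v_{klm})+O(\lambda^{-\infty}).
\]
By \eqref{eq3} and Step 2, the last integrand is a Gaussian family of order $2-3s$, with phase $\theta_1+\dots+\theta_4$ and core $\gamma_1\cap\dots\cap\gamma_4$. If the core is empty, it is negligible. By (G1), the non-resonant points contribute $O(\lambda^{-\infty})$.

We compute the symbol at a resonant point $z$. Only the terms of $\cE_1,\cE_2,\cE_3$ with two derivatives contribute. On sections without scalar part, these terms are the derivatives of $\cE^0$ at the constant metric $\hat g(z)$, and they have no scalar part. The symbols of the $v_k$ have no scalar part, by Lemma \ref{lem_test}(iii). Hence \eqref{eq2} shows that the symbol of $v_{kl}$ at $z$ has no scalar part and solves \eqref{flat2}. By \eqref{eq3} and \eqref{def_T}, the symbol of the integrand is $-T_{\hat g(z)}$, evaluated at $\rho_je_j$ and the symbols of $v_k,v_l,v_m$. By Lemma \ref{lem_T}(i) this equals
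\[
-\beta_k\beta_l\beta_m\,\rho_1\rho_2\rho_3\rho_4\,T_{\hat g(z)}(\boldsymbol\xi,\boldsymbol e).
\]
Applying (G3) and summing over $j$ and $z$ gives \eqref{main_formula}.
\end{proof}

\section{Construction of the skies and the metric}\label{sec_geo}

We now assume the hypotheses of Theorem \ref{th_main}. As $\epsilon\to0$, the law $\mathcal D_\epsilon$ converges to the point mass at $\hat\Phi^*\hat g$. Hence the two background metrics agree on $V$, which we regard as a subset of both spacetimes. The time orientations agree as well, since $\mu$ is future pointing in both. We can therefore use the same test sections and the same functions $O_f$ in the two spacetimes.

Lemma \ref{lem_cumulant} gives $c_4(\lambda)=\tilde c_4(\lambda)$. Applied to $f$ and $\overline f$, together with Lemma \ref{lem_test}(iv), it also gives
\begin{equation}\label{same_n}
s=\tilde s,\qquad n=\tilde n\quad\text{over }V.
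\end{equation}

\subsection{Rays and skies}

Fix $y\in V$. Choose a small open piece $S\subset V$ of a spacelike hypersurface, slightly to the future of $y$, and a neighbourhood $V_y\subset V\setminus S$ of $y$, with two properties. Every future directed null geodesic from $V_y$ reaches $S$ without leaving $V$, and $S$ is acausal in both spacetimes. This is possible by strong causality.

Let $\cR$ be the five-dimensional manifold of null directions over $S$. Its elements are called \emph{rays}. A ray $r$ defines compact past directed null geodesic segments $\gamma_r\subset M$ and $\tilde\gamma_r\subset\tilde M$, from $S$ to $\Sigma$ and to $\tilde\Sigma$. They depend continuously on $r$. Put
\[
\cL=\bigcup_{r\in\cR}\gamma_r,\qquad \cL^\circ=\cL\setminus(S\cup\Sigma),\qquad
\Sky(z)=\{r\in\cR;\ z\in\gamma_r\},
\]
and define $\tilde\cL$, $\tilde\cL^\circ$, $\tSky$ in the same way. A null geodesic meets $S$ at most once, and then transversally. From this and strong causality we have the following facts.
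\begin{itemize}
\item[(S1)] The set $\cL^\circ$ is open in $M$ and dense in $\cL$. For $z\in\cL$, the sky $\Sky(z)$ is a non-empty closed embedded surface in $\cR$, parametrized by an open set of null directions at $z$. If $z_i\to z$ in $\cL$, then every $r\in\Sky(z)$ is a limit of rays $r_i\in\Sky(z_i)$.
\item[(S2)] If $r\ne r'$, then $\gamma_r\cap\gamma_{r'}$ is finite, and the segments have different directions at each of its points. Every point of $\cL$ has a neighbourhood in which the skies of two distinct points share at most one ray.
\end{itemize}

We say that two points \emph{overlap} if the intersection of their skies contains a non-empty open subset of one sky. As both skies are embedded surfaces, that subset is then open in the other sky too. By (NR), distinct points of $\cL$ do not overlap.

There are three end point maps, from $\cR$ to $S$, to $\Sigma$ and to $\tilde\Sigma$, and their fibres are skies. A list of rays is \emph{separated} if each of the three maps takes distinct values on its members. Proposition \ref{prop_main} applies, in both spacetimes, to every separated quadruple.

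\subsection{Detecting intersections}

The next two lemmas do not use (NR) for $M$, so they remain true with the two spacetimes interchanged.

\begin{lemma}\label{lem_detect}
Let $z\in\cL^\circ$ and $r_1\in\Sky(z)$. Let $r_2\in\Sky(z)$ be such that $(r_1,r_2)$ is separated. Except for at most one such $r_2$, there are a neighbourhood $\cN$ of $r_1$ in $\Sky(z)$, a diffeomorphism $\jmath$ of $\cN$ onto a neighbourhood of $r_2$ in $\Sky(z)$ with $\jmath(r_1)=r_2$, and a smooth curve $\Gamma\subset\cN$, with the following property.

If $r_3\in\cN\setminus\Gamma$, $r_4=\jmath(r_3)$, and $(r_1,r_2,r_3,r_4)$ is separated, then there are test sections for these rays for which $z$ is resonant and the limit \eqref{main_formula} is non-zero. Consequently $\tilde\gamma_{r_1},\dots,\tilde\gamma_{r_4}$ have a common point.
\end{lemma}

\begin{proof}
Let $\xi_1,\xi_2$ be future pointing null covectors at $z$ in the directions $r_1,r_2$. Their sum is timelike. For each null direction $r_3$ at $z$ there is a unique non-zero covector $\xi_3$ in that direction for which $\xi_4=-\xi_1-\xi_2-\xi_3$ is null. Both $\xi_3$ and $\xi_4$ are past pointing. Let $\jmath(r_3)$ be the direction of $\xi_4$. Then $\jmath$ is a smooth involution of the sphere of null directions at $z$, and $\jmath(r_1)=r_2$.

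Write $\nu=1/n$. This is a smooth positive function of degree $s$ on the null covectors at $z$ whose directions lie in $\Sky(z)$. By Lemma \ref{lem_test}(iii), $\sum_j\beta_j^{-1}=i\Delta(r_3)$, where
\begin{equation}\label{def_Delta}
\Delta(r_3)=\nu(\xi_1)+\nu(\xi_2)-\nu(-\xi_3)-\nu(-\xi_4).
\end{equation}
At $r_3=r_1$ the function $\Delta$ vanishes. The first variations of $-\xi_3$ there fill the plane $\xi_1^\perp\cap\xi_2^\perp$, and on this plane $d\Delta=d\nu_{\xi_2}-d\nu_{\xi_1}$.

By Euler's identity, $d\nu_{\xi_1}(\xi_1)=s\nu(\xi_1)\ne0$. So the kernel of $d\nu_{\xi_1}$ is a spacelike plane in $\xi_1^\perp$, and it equals $\xi_1^\perp\cap\xi_2^\perp$ for exactly one null direction of $\xi_2$. We exclude this direction. Since $d\nu$ is homogeneous of degree $s-1>0$, we can scale $\xi_2$ down until $d\Delta(r_1)\ne0$. Then $\Gamma=\{\Delta=0\}$ is a smooth curve near $r_1$.

Transport the covectors $\xi_j$ to $S$. Choose phases $\theta_1,\theta_2$, and real polarizations $e_1,e_2$ with $\pair{e_j,e_j}>0$. Choose the initial values of $\theta_3,\theta_4,e_3,e_4$ to depend smoothly on $r_3$ and to equal those of $-\overline{\theta_1},-\overline{\theta_2},e_1,e_2$ at $r_3=r_1$. Then $\rho_3=\overline{\rho_1}$ and $\rho_4=\overline{\rho_2}$ at $r_3=r_1$.

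Every resonant point $z'$ belongs to the fixed finite set $\gamma_{r_1}\cap\gamma_{r_2}$. Suppose that $r_3\to r_1$ through values for which the quadruple is separated and $z'$ is resonant. By \eqref{def_A} and Lemma \ref{lem_T}(iii), $\pair{\xi_1,\xi_3}(z')A_{z'}$ converges to
\[
\tfrac18\pair{\xi_1,\xi_2}^2\pair{e_1,e_1}\pair{e_2,e_2}\,|\rho_1\rho_2|^2\int_{T_{z'}M}e^{-\im\nabla^2(\theta_1+\theta_2)(x,x)}\,dV_{\hat g(z')}>0,
\]
with all quantities evaluated at $z'$. Moreover $\pair{\xi_1,\xi_3}(z')>0$, since these null covectors are not parallel and have opposite time orientations. Hence, after shrinking $\cN$, every $A_{z'}$ in \eqref{main_formula} has positive real part. The sum contains $A_z$, so it is not zero.

Thus the limit \eqref{main_formula} is non-zero for $r_3\notin\Gamma$. As $\tilde c_4=c_4$, the last assertion follows from Proposition \ref{prop_main} in $\tilde M$.
\end{proof}

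\begin{lemma}\label{lem_sky}
Suppose that distinct points of $\tilde\cL$ do not overlap. Then for each $z\in\cL$ there is a unique $F(z)\in\tilde\cL$ with $\Sky(z)\subset\tSky(F(z))$, and $F$ is continuous.
\end{lemma}

\begin{proof}
Uniqueness is immediate. Call $z\in\cL^\circ$ \emph{good} if none of the three end point maps is constant on a non-empty open subset of $\Sky(z)$.

We first show that good points are dense. Let $\pi$ be one of the three maps, and let $\mathcal U$ belong to a countable base of open sets of $\cR$. Consider the set $Y$ of those $z\in\cL^\circ$ for which $\Sky(z)\cap\mathcal U$ is non-empty and $\pi$ is constant on it. By (S1), $Y$ is relatively closed in the open set $\{z\in\cL^\circ;\ \Sky(z)\cap\mathcal U\ne\emptyset\}$.

Suppose that $Y$ has an interior point $z$. Take $r\in\Sky(z)\cap\mathcal U$ and a point $z'\in\gamma_r\cap Y$ close to $z$, $z'\ne z$. Both $\Sky(z)\cap\mathcal U$ and $\Sky(z')\cap\mathcal U$ are neighbourhoods of $r$ in the surface $\pi^{-1}(\pi(r))$, which contradicts (S2). So $Y$ is nowhere dense, and good points are dense by Baire's theorem.

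Let $z$ be good and $r_1\in\Sky(z)$. Call $r_2$ a \emph{partner} of $r_1$ if Lemma \ref{lem_detect} applies to $(r_1,r_2)$. The partners of $r_1$ contain a dense open subset of $\Sky(z)$. Fix one of them. Since $z$ is good, the pairs $(r_1,r_3)$ and $(r_2,\jmath(r_3))$ are separated for a dense open set of $r_3\in\cN$. If $\cN$ is small, the other pairs are separated by continuity.

Write $\tilde\gamma_{r_1}\cap\tilde\gamma_{r_2}=\{\tilde z_1,\dots,\tilde z_m\}$. By Lemma \ref{lem_detect}, the union of the relatively closed sets
\[
\cN_i=\{r_3\in\cN;\ r_3\in\tSky(\tilde z_i)\text{ and }\jmath(r_3)\in\tSky(\tilde z_i)\},\qquad i=1,\dots,m,
\]
is dense in $\cN$, hence equal to $\cN$. Therefore
\begin{equation}\label{interior}
\text{some $\cN_i$ has interior points arbitrarily close to $r_1$.}
\end{equation}

Let $\mathcal G$ be the set of rays that have a neighbourhood in $\Sky(z)$ contained in a single sky $\tSky(\tilde z)$. It is open, and dense by \eqref{interior}. Since distinct points of $\tilde\cL$ do not overlap, the point $\tilde z=\zeta(r)$ is uniquely determined by $r\in\mathcal G$ and is locally constant. If $r_1\in\mathcal G$ and $r_2\in\mathcal G$ is a partner of $r_1$, then \eqref{interior} gives $\zeta(r_1)=\tilde z_i=\zeta(r_2)$. Any two rays in $\mathcal G$ have a common partner in $\mathcal G$, so $\zeta$ is constant. Skies are closed, and hence $\Sky(z)\subset\tSky(\zeta)$. This defines $F$ at good points.

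Finally, let $z_i\to z$ in $\cL$, with $F(z_i)$ defined. For $r\in\Sky(z)$ choose $r_i\in\Sky(z_i)$ converging to $r$. Since $F(z_i)\in\tilde\gamma_{r_i}$, the sequence $F(z_i)$ is relatively compact, and all its limit points lie on $\tilde\gamma_r$. As $r$ is arbitrary, every limit point $\tilde z$ satisfies $\Sky(z)\subset\tSky(\tilde z)$. This proves both the existence of $F$ on all of $\cL$ and its continuity.
\end{proof}

\subsection{The conformal class and the conformal factor}

\begin{lemma}\label{lem_conf}
There is a homeomorphism $F:\cL\to\tilde\cL$ with $\Sky(z)=\tSky(F(z))$ for all $z$. It maps each $\gamma_r$ onto $\tilde\gamma_r$, it is the identity on $S\cup V_y$, and it restricts to a conformal diffeomorphism $\cL^\circ\to\tilde\cL^\circ$.
\end{lemma}

\begin{proof}
By (NR) and Lemma \ref{lem_sky} with the spacetimes interchanged, there is a continuous map $\tilde F:\tilde\cL\to\cL$ with $\tSky(\tilde z)\subset\Sky(\tilde F(\tilde z))$. It maps $\tilde\gamma_r$ into $\gamma_r$. If two points of $\tilde\gamma_r$ have the same image $z$, then both their skies are neighbourhoods of $r$ in $\Sky(z)$. By (S2), this cannot happen for distinct nearby points. So $\tilde F|_{\tilde\gamma_r}$ is a locally injective continuous map between intervals, and hence it is injective.

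If two points of $\tilde\cL$ overlap, then their images overlap, and so the images coincide. The two points also lie on a common $\tilde\gamma_r$, so they are equal. Thus Lemma \ref{lem_sky} applies in the other direction as well and gives $F$. The inclusions of skies show that $F$ and $\tilde F$ are inverse to each other and that corresponding skies are equal.

In particular, $F$ maps $\gamma_r$ homeomorphically onto $\tilde\gamma_r$, so $F(\cL^\circ)=\tilde\cL^\circ$. If $z\in\gamma_r$ is joined to $S$ by a piece of $\gamma_r$ inside $V$, then $\Sky(z)$ and $\tSky(z)$ agree near $r$, and so $F(z)=z$. This applies to all $z\in S\cup V_y$.

Near a point of $\cL^\circ$ choose smooth maps $z\mapsto r_j(z)\in\Sky(z)$, $j=1,2$, with $r_1\ne r_2$. Then $F(z)$ is a continuously varying intersection point of the curves $\tilde\gamma_{r_1(z)}$ and $\tilde\gamma_{r_2(z)}$, whose directions there are different. In a suitable projection to two coordinates the curves cross transversally, so $F$ is smooth by the implicit function theorem. The same holds for $F^{-1}$. Finally, $dF_z$ maps an open set of null directions to null directions. A quadratic form that vanishes on an open subset of the light cone is a multiple of the metric, so $F$ is conformal.
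\end{proof}

\begin{proposition}\label{prop_iso}
The map $F:\cL^\circ\to\tilde\cL^\circ$ is an isometry.
\end{proposition}

\begin{proof}
Identify the two sets by $F$ and write $\tilde g=\Omega^2\hat g$. By the previous proof, $\Omega=1$ near the initial piece of each $\gamma_r$. Let $z\in\cL^\circ$ be a good point, and choose a separated quadruple and test sections as in Lemma \ref{lem_detect}. By (NR), we can take $r_3$ outside the skies of the finitely many points of $\gamma_{r_1}\cap\gamma_{r_2}$ other than $z$. Then $z$ is the only common point of the four segments, in both spacetimes. The numbers $\beta_j$ are the same in both by \eqref{same_n}. Hence \eqref{main_formula} gives
\[
\tilde A_z=A_z\ne0 .
\]

We compare the two sides using \eqref{def_A}. The eikonal equation is conformally invariant, so the covectors $\xi_j$ and the Taylor series of $\theta_j$ along $\gamma_{r_j}$ are the same for both metrics. The Hessian of $\sum_j\theta_j$ at its critical point $z$ does not depend on the connection. Equation \eqref{rho} says that $\dv(\rho^2\nabla\theta)=0$ on the geodesic. The density $|g|^{1/2}g^{ab}$ is multiplied by $\Omega^2$, and therefore $\tilde\rho_j=\Omega^{-1}\rho_j$.

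Let $X$ be a vector field orthogonal to the geodesic $\gamma$. The transformation law of the connection gives $\tilde\nabla_{\dot\gamma}(\Omega^{-1}X)=\Omega^{-1}\nabla_{\dot\gamma}X$ modulo $\dot\gamma$. Lowering two indices, we obtain $\tilde e_j=\Omega^2e_j$ modulo pure gauge. By Lemma \ref{lem_T}(i) and (ii),
\[
\tilde A_z=\Omega(z)^{-4}\,\Omega(z)^2A_z .
\]
Thus $\Omega(z)=1$. Good points are dense, so $\Omega=1$ in $\cL^\circ$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{th_main}]
For $y\in V$ let $F_y$ be the isometry constructed above. It is the identity on $V_y$. Let $\eta$ be a past pointing null or zero vector at a point of $V_y$. The geodesic with initial velocity $\eta$ is part of some $\gamma_r$. Therefore $\exp\eta$ is defined and lies in $\{t>0\}$ if and only if the same holds in $\tilde M$, and then
\begin{equation}\label{Fexp}
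F_y(\exp\eta)=\widetilde\exp\,\eta .
\end{equation}

For $z\in\cS$ let $\tau(z)\in(0,1)$ be the least $\tau$ for which $z\in J^-(\mu(\tau))$. This function is continuous, since $\{\tau(z)\le a\}=\cS\cap J^-(\mu(a))$ is relatively closed and $\{\tau(z)<a\}=\cS\cap I^-(\mu(a))$ is open. Its level sets are
\[
C_\tau=\{t>0\}\cap J^-(\mu(\tau))\setminus I^-(\mu(\tau)).
\]
Each $z\in C_\tau$ has the form $\exp\eta$, with $\eta$ null or zero at $\mu(\tau)$. Define $F(z)=F_y(z)$ for any $y$ with $\mu(\tau(z))\in V_y$. By \eqref{Fexp} this does not depend on $y$. By the continuity of $\tau$, the map $F$ agrees locally with one $F_y$, so it is a local isometry into $\tilde M$.

We claim that $F(C_\tau)\subset\tilde C_\tau$. Otherwise $\widetilde\exp\,\eta\in I^-(\mu(\tau))$ for some $\eta$ with $\exp\eta\in C_\tau$. Then the geodesic in $\tilde M$ has a null cut point $\widetilde\exp(a\eta)$ with $0<a<1$. In a globally hyperbolic spacetime, such a point is either conjugate to $\mu(\tau)$ or joined to it by a second null geodesic \cite[Th.~9.15]{BEE}. The segments involved lie in $\tilde\cL^\circ$, so the isometry $F_y^{-1}$ transfers either alternative to $\exp(a\eta)$. In both cases $\exp\eta\in I^-(\mu(\tau))$, a contradiction.

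The same construction with the maps $F_y^{-1}$ gives a map $\tilde C_\tau\to C_\tau$, which is inverse to $F$ by \eqref{Fexp}. Hence $F:\cS\to\tilde\cS$ is an isometry.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
The set $\cS$ is connected, since each of its points is joined to $\mu$ within some $C_\tau$. Identify $\cS$ with $\tilde\cS$ by $F$. The Ricci tensors agree, so by \eqref{ein},
\[
d\hat\phi\otimes d\hat\phi+\cV(\hat\phi)\hat g=d\tilde\phi\otimes d\tilde\phi+\tilde\cV(\tilde\phi)\hat g\quad\text{in }\cS .
\]
In case (a) the cosmological constants are thus equal. In case (b), the difference of the two gradient terms has rank at most two. Hence $\cV(\hat\phi)=\tilde\cV(\tilde\phi)$ and $d\tilde\phi=\pm d\hat\phi$. The sign is constant because $d\hat\phi$ has no zeros. After a substitution as in the statement, we have $\tilde\phi=\hat\phi$ in $\cS$. The potentials then agree on an interval, and everywhere by analyticity.

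The open sets $D$ and $\tilde D$ are causally convex, hence globally hyperbolic. Let $t'$ be a smooth Cauchy temporal function on $D$, and put $C=\{t'=t'(p^-)+1\}$. This is a spacelike Cauchy surface of $D$, and it is contained in $\cS$.

We show that $C$ is also a Cauchy surface of $\tilde D$. An inextendible timelike curve in $\tilde D$ eventually leaves $J^-(p^-)$, as one sees from a Cauchy temporal function on $\tilde D$, and it does not return. So its part in $\tilde\cS=\cS$ is a non-empty final segment, which is inextendible in $\cS$. Extend this segment to an inextendible timelike curve in $D$. The added part lies in $J^-(p^-)$, and the extended curve meets $C$ exactly once. Hence so does the original curve.

Thus $D$ and $\tilde D$ are globally hyperbolic developments of the same data on $C$, and both are diffeomorphic to $\R\times C$. By the theorem of Choquet-Bruhat and Geroch \cite{CBG}, see \cite[Ch.~16]{Ri} for scalar fields, both embed isometrically into the maximal development of these data, by maps that agree to first order on $C$. Since $\cS$ is connected, the embeddings agree on $\cS$.
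\end{proof}

\appendix
\section{Existence of stochastic backgrounds}

\begin{proposition}
Let $\hat u$ be a background. Suppose that $\overline\cO\cap\Sigma\ne\Sigma$, or that $\Sigma$ is compact and the linearized constraint operator is surjective. Then for every sufficiently large $s$ there is a stochastic background on $\hat u$ with spectrum of degree $-s$.
\end{proposition}

\begin{proof}
In the first case, let $\Sigma_0\subset\Sigma$ be a relatively compact open set with smooth boundary that contains $\overline\cO\cap\Sigma$ and is not dense. In the second case let $\Sigma_0=\Sigma$.

\emph{The constraints.} For Cauchy data $d$ of $u-\hat u$, let $\Psi(d)$ consist of $Z(u)|_\Sigma$ and the Hamiltonian and momentum constraints. Let $\Psi'=D\Psi(0)$. Consider the quasilinear wave system
\begin{equation}\label{reduced}
\Ric(g)_{ab}-\nabla^g_{(a}Z_{b)}=(d\phi\otimes d\phi+\cV(\phi)g)_{ab},\qquad
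\Box_g\phi+\pair{Z,d\phi}_g=\cV'(\phi),
\end{equation}
whose linearization is $Pv=0$. By the Bianchi identity, $Z$ satisfies a homogeneous wave equation. So if $\Psi(d)=0$ on an open subset of $\Sigma$, the solution satisfies \eqref{ein}--\eqref{gauge} in its domain of dependence, as in \cite[Ch.~14]{Ri}. The same holds for the linearized problem.

There is a matrix $R$ of classical pseudodifferential operators with compactly supported kernels, bounded from $H^{m-1}\times H^{m-2}$ to $H^m\times H^{m-1}$, such that
\begin{equation}\label{right_inv}
\Psi'Rb=b\quad\text{on }\Sigma_0 .
\end{equation}
Indeed, the gauge equations can be solved algebraically for the normal derivatives of lapse and shift. The linearized constraint operator is underdetermined elliptic in the sense of Douglis and Nirenberg, already in the gravitational data. Its adjoint equation is of finite type, so a solution that vanishes on an open set vanishes on all of $\Sigma$; see \cite{Mo,CD}.

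Ellipticity gives $R_0$ with $\Psi'R_0=1-R_1$ on $\Sigma_0$, where $R_1$ is smoothing. Under either hypothesis, the adjoint equation has no non-zero solution supported in $\overline{\Sigma_0}$. Hence the range of $\Psi'$ on test functions restricts to a dense subspace of $C^\infty(\overline{\Sigma_0})$. By adding a finite rank smoothing operator to $R_0$, we can make the kernel of $R_1$ small over $\overline{\Sigma_0}$. After extending this kernel from $\overline{\Sigma_0}$ with small $L^2$ norm, we may take $R=R_0(1-R_1)^{-1}$.

\emph{The Gaussian field.} Let $e_0$ be a unit timelike vector field. Give $\Sym^2$ one quarter of the Euclidean inner product induced by $\hat g+2e_0^\flat\otimes e_0^\flat$, and let $\zeta$ be the corresponding white noise on $M$. For $\xi$ near the light cone, let $\Pi(x,\xi)$ be the orthogonal projection onto the plane
\[
\{e;\ \tr e=0,\ e(e_0,\cdot)=0,\ \iota_\xi e=0\}.
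\]
Let $A_0$ be a real classical pseudodifferential operator of order $(1-s)/2$, with compactly supported kernel and principal symbol $a\Pi$. Here $a\ge0$ is even, supported near the light cone, and positive on the null covectors over $\overline{\Sigma_0}$.

The symbol of $G$ is surjective and annihilates the range of $\Pi$. If $G^-$ is a properly supported right parametrix of $G$ with values in $\Sym^2$, then $A=(1-G^-G)A_0$ has the same principal symbol as $A_0$, and $GA$ is smoothing. The field $W_0=EA\zeta$ has covariance $EQE^t$, where $Q=AA^t$ has principal symbol $a^2\Pi$. For null $\xi$ and $e\in\cP_\xi$, the tensor $\Pi e-e$ is pure gauge. Thus (B2) holds with $q=a^2$.

Fix a large $m_0$. For large $s$, the Cauchy data $d_0$ of $W_0$ lie almost surely in $H^{m_0}\times H^{m_0-1}$, and they have a fixed compact support. Since $GP=(G\cK)G$ and $GA$ is smoothing, $GW_0$ is the image of $\zeta$ under a smoothing operator. The same holds for $\Psi'd_0$, because $\cE_1W_0=-\cK GW_0$. Let $W$ solve $PW=0$ with data $d_0-R\Psi'd_0$. Its covariance differs from that of $W_0$ by a smooth kernel. Let $\cX$ consist of the solutions whose data are supported in a fixed large compact set and satisfy $\Psi'd=0$ on $\Sigma_0$. Then (B1) holds by \eqref{right_inv}.

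\emph{The non-linear solution.} Let $\chi\in C_0^\infty(\Sigma_0)$ equal one near $\overline\cO\cap\Sigma$. For small $v\in\cX$ with data $d$, the implicit function theorem gives a solution $b=b(d)$ of
\[
b=-\chi\,(\Psi-\Psi')(d+Rb),
\]
which is smooth in $d$ and has $b(0)=0$ and $Db(0)=0$. By \eqref{right_inv}, $\Psi(d+Rb)=0$ where $\chi=1$. Differentiating the equation at $d=0$ shows inductively that all derivatives of $b$ are pseudodifferential polynomials.

Let $u(v)$ solve \eqref{reduced}, with $u(v)-\hat u$ having data $d+Rb(d)$. For large $m_0$ and small $v$, energy estimates show that $u(v)$ exists on $\overline\cO$ and is a $C^4$ function of $v$ with values in $C^{10}(\overline\cO)$. This gives (B3), and for (B4) we may take $\Phi=\hat\Phi$.
\end{proof}

\end{document}
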